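\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Symp}{\mathrm{Symp}^\omega_\alpha}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\numberwithin{equation}{section}

\title{Analytic ergodic pseudo-rotations of the torus and the cylinder for every non-Brjuno rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
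For every non-Brjuno number $\alpha$, we construct analytic symplectomorphisms of the torus with rotation vector $(\alpha,0)$ which are minimal, uniquely ergodic and weakly mixing. They are arbitrarily close to the rotation on an arbitrarily large complex strip, and their lifts to the infinite cylinder are ergodic. Conversely, when $\alpha$ is a Brjuno number, every analytic pseudo-rotation with this rotation vector which is close to the rotation is conjugate to it. This settles on the torus a question that Fayad and Krikorian asked for the disk.
\end{abstract}

\tableofcontents

\section{Introduction}

The Approximation by Conjugacy (AbC) method of Anosov and Katok \cite{AK} produces ergodic symplectomorphisms as limits of conjugates of rotations. These maps are \emph{pseudo-rotations}: they have finitely many periodic points, and none at all on the torus or the cylinder. In the smooth category the arithmetic of the method is understood. Fayad and Saprykina \cite{FS} showed that it gives weakly mixing examples for every Liouville rotation number. On the disk, Diophantine numbers are excluded by a theorem of Herman \cite{FKlast}.

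In the analytic category, the method was first carried out on tori \cite{Fu,Sa,FS,BK} and on odd spheres \cite{FaKa}. Berger \cite{Be1,Be2} then extended it to the cylinder, the sphere and the disk, and Delaporte \cite{De1,De2} used Berger's principle to obtain ergodic pseudo-rotations of the last two surfaces. This answered the first part of \cite[Question 5]{FK}. The second part of that question asks whether the rotation number can be any non-Brjuno number, that is, any irrational $\alpha$ whose convergents have denominators $Q_n$ satisfying
\[
\sum_n \frac{\log Q_{n+1}}{Q_n}=\infty .
\]
On the disk this condition is necessary, by R\"ussmann's theorem \cite{Ru}.

The known analytic constructions ask for much more, even on the torus. Furstenberg's skew products \cite{Fu} that are isotopic to the identity and have no vertical drift require $\limsup_n Q_n^{-1}\log Q_{n+1}>0$. The weakly mixing maps of \cite{FS} require $|\alpha-p/q|<\exp(-q^{1+\delta})$ infinitely often, for some $\delta>0$. The non-standard realizations of \cite{BK} and the schemes of \cite{Be1,Be2,De1,De2} use still faster approximations. None of them reaches, for instance, a number with $\log Q_{n+1}\sim Q_n/n$.

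We show that on the torus the Brjuno condition is exactly the threshold. Let $R_\alpha(\theta,y)=(\theta+\alpha,y)$. Let $\Symp$ be the set of analytic area-preserving diffeomorphisms $f=R_\alpha+P$ of $\T^2$ such that $P:\T^2\to\R^2$ has zero mean. We write $|\cdot|_\rho$ for the supremum norm on the complex strip of width $\rho$.

\begin{mainthm}\label{thm:A}
Let $\alpha$ be a non-Brjuno number and let $\rho,\epsilon>0$. There exists $f\in\Symp$ with $|f-R_\alpha|_\rho<\epsilon$ which is minimal, uniquely ergodic and weakly mixing.
\end{mainthm}

Such a map has no periodic point. By unique ergodicity, every orbit has rotation vector $(\alpha,0)$. Its lift to the infinite cylinder $\A=\T\times\R$ is exact symplectic and has no periodic point.

\begin{mainthm}\label{thm:B}
The map of Theorem \ref{thm:A} can be chosen so that its lift to $\A$ is ergodic for the area measure.
\end{mainthm}

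\begin{mainthm}\label{thm:C}
Let $\alpha$ be a Brjuno number and let $\rho>0$. There exists $\epsilon>0$ such that every $f\in\Symp$ without periodic points and with $|f-R_\alpha|_\rho<\epsilon$ is $C^1$-conjugate to $R_\alpha$.
\end{mainthm}

Hence, for irrational $\alpha$, \emph{the rotation $R_\alpha$ is an analytic limit of ergodic pseudo-rotations in $\Symp$ if and only if $\alpha$ is not a Brjuno number}. We stress that the question of \cite{FK} concerns the disk, where we leave it open. Our last conjugacy moves every horizontal circle by a large amount, so the proof does not apply in the presence of a fixed point or of a boundary.

Let us explain the construction. Put $\beta=q\alpha-p$ and $\delta=q^{-1}\log(1/|\beta|)$. Conjugating $R_\alpha$ by a shear of frequency $q$ and amplitude $A$ changes it by about $|\beta|Ae^{2\pi qh}$ at distance $h$ from the real torus. A large shear is therefore affordable only when $h$ is at most of the order of $\delta$, and this is why exponential approximations were needed.

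Our observation is that this estimate only matters where the complex orbits are recurrent. On a region that they cross in finite time, one can hope for a \emph{clock}, that is, a function $\tau$ which increases by $1$ at each iterate. Subtracting $\beta\tau$ from the phase of the shear makes it commute exactly with the dynamics, however large it is. Moreover, a shear which is tiny on the real torus creates a new clock, whose domain is closer to the real torus by a fixed multiple of $\delta$. Since the sum of the numbers $\delta$ diverges, after finitely many resonances we can afford a large shear.

Several ideas come from earlier work. The accumulation of the terms $Q_n^{-1}\log Q_{n+1}$ is the mechanism of Yoccoz's non-linearizable germs \cite{Yo}; clocks replace here his use of the uniformization theorem. We glue shears with a smooth cut-off, which slightly deforms the complex structure. Allowing such deformations and removing them only at the end is Berger's idea \cite{Be2}. Large sinusoidal shears were used to get weak mixing in \cite{FS}. Theorem \ref{thm:C} is a KAM statement in the spirit of R\"ussmann and Herman \cite{Ru,FKlast}. We prove it because no fixed point or invariant curve is given in advance.

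In Section \ref{sec:scheme} we define deformed rotations and deduce Theorems \ref{thm:A} and \ref{thm:B} from two propositions. The first one contains the arithmetic and is proved in Section \ref{sec:erg}. The second one restores analyticity and is proved in Section \ref{sec:straight}. Section \ref{sec:brjuno} proves Theorem \ref{thm:C}.

\section*{Notation}
\addcontentsline{toc}{section}{Notation}

\paragraph{Surfaces and spaces.}
We set $\T=\R/\Z$ and $\X=(\C/\Z)^2$, with coordinates $(\theta,y)$ and holomorphic form $\omega=d\theta\wedge dy$. Complex conjugation is denoted by $\sigma$, and its fixed set is $\T^2$. A map or function is \emph{real} if it commutes with conjugation, and a form $\Omega$ is real if $\sigma^*\Omega=\overline\Omega$. We put
\[
B_\rho=\{(\theta,y)\in\X:\ |\Im\theta|<\rho,\ |\Im y|<\rho\}.
\]
A map on an open subset of $\X$ is \emph{smooth} if it is $C^\infty$ in the real sense, with bounded derivatives of every order. The $C^r$ norm is $\|\cdot\|_r$. We write our maps as $\id+D$ or $R_\alpha+E$, with $D$ and $E$ taking values in $\C^2$. This fixes their lifts, in particular from $\T^2$ to $\A$.

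\paragraph{Shears.}
For a linear form $\varphi=a\theta+by$, let $\varphi^\perp=(-b,a)$. If $\lambda$ is an affine function with linear part $\varphi$ and $G$ is holomorphic, the map $z\mapsto z+G(\lambda(z))\varphi^\perp$ is called a \emph{shear}. It preserves $\lambda$ and $\omega$.

\paragraph{Arithmetic.}
The denominators $Q_n$ grow at least exponentially. They satisfy
\[
\frac1{2Q_{n+1}}\le \mathrm{dist}(Q_n\alpha,\Z)\le\frac1{Q_{n+1}},
\qquad
\mathrm{dist}(j\alpha,\Z)\ge\frac1{2Q_n}\quad\text{for }0<|j|<Q_n.
\]

\paragraph{Averages.}
We write $S_N^gu=\frac1N\sum_{n=1}^Nu\circ g^n$, and we let $L^1_0(\A)$ be the space of integrable functions with zero integral. Suppose that $g=K^{-1}\circ R_\alpha\circ K$, with $K$ area-preserving and $\alpha$ irrational. Then $S^g_Nu$ has a limit $S^g_\infty u$, obtained by averaging $u\circ K^{-1}$ on horizontal circles and composing with $K$. The convergence is uniform for $u\in C^0(\T^2)$, and holds in $L^1$ for $u\in L^1(\A)$.

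\section{Deformed rotations}\label{sec:scheme}

The real Jacobian of a map $\Psi$ is the ratio of $\Psi^*\omega\wedge\overline{\Psi^*\omega}$ to $\omega\wedge\overline\omega$. We can therefore fix $\eta_0\in(0,1/2)$ such that $|\Psi^*\omega-\omega|<\eta_0$ forces this Jacobian to be at least $1/2$.

\begin{defin}\label{def:rot}
A \emph{deformed rotation} on $B_\rho$ is a pair of smooth real maps
\[
\Psi=\id+D:B_{\rho+1}\to\X,\qquad F=R_\alpha+E:B_\rho\to\X
\]
such that:
\begin{enumerate}[label=\alph*)]
\item $\|E\|_0<1/2$ and $\|\Psi^*\omega-\omega\|_0<\eta_0$;
\item $E=D-D\circ F$, so that $\Psi\circ F=R_\alpha\circ\Psi$;
\item $\Psi$ restricts to an area-preserving diffeomorphism of $\T^2$.
\end{enumerate}
Its \emph{real part} is $F|_{\T^2}$. Its \emph{$C^r$ defect} is $\|\Psi^*\omega-\omega\|_r+\|E\|_r$.
\end{defin}

The map $F$ preserves $\Psi^*\omega$. The map $\Psi$ is a local diffeomorphism, but it need not be injective on the complex domain, nor close to the identity.

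\begin{defin}
A sequence $(g_i)$ of area-preserving conjugates of $R_\alpha$ is \emph{equidistributing} if:
\begin{enumerate}[label=(E\arabic*)]
\item $S^{g_i}_\infty u\to\int u$ uniformly, for every $u\in C^0(\T^2)$;
\item there are integers $N_i$ such that $\int (u\circ g_i^{N_i})\,v\to\int u\int v$ for all $u,v\in L^2(\T^2)$;
\item $S^{g_i}_\infty v\to0$ in $L^1(\A)$, for every $v\in L^1_0(\A)$.
\end{enumerate}
\end{defin}

\begin{fact}\label{fact:conj}
Let $(g_i)$ be equidistributing. Let $K_i=\id+D_i$ and $K=\id+D$ be area-preserving diffeomorphisms of $\T^2$ with $D_i\to D$ uniformly. Then $(K_i^{-1}\circ g_i\circ K_i)$ is equidistributing.
\end{fact}

\begin{proof}
In each of the spaces $C^0(\T^2)$, $L^2(\T^2)$ and $L^1(\A)$, we have $u\circ K_i^{-1}\to u\circ K^{-1}$. The operators in (E1)--(E3) have norm at most $1$.
\end{proof}

Theorems \ref{thm:A} and \ref{thm:B} rest on the following two propositions.

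\begin{prop}\label{prop:main}
Let $\alpha$ be a non-Brjuno number and let $\rho,r\ge1$. There is a sequence of deformed rotations on $B_\rho$ whose $C^r$ defects tend to $0$ and whose real parts are equidistributing.
\end{prop}

\begin{prop}\label{prop:straight}
For all $\rho,\epsilon>0$ there are $\rho',r_0\ge1$ and $\eta>0$ with the following property. Let $\Omega$ be a smooth, real, closed, complex-valued $2$-form on $B_{\rho'+1}$, with $\Omega\wedge\Omega=0$ and $\Omega|_{\T^2}=\omega|_{\T^2}$. Let $F=R_\alpha+E$ be a smooth real map on $B_{\rho'}$ preserving $\Omega$. Assume that
\[
\|\Omega-\omega\|_{r_0}+\|E\|_{r_0}<\eta .
\]
Then $F|_{\T^2}$ is conjugate, by a smooth area-preserving diffeomorphism close to the identity, to an analytic area-preserving map $f$ with $|f-R_\alpha|_\rho<\epsilon$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Take $\rho',r_0,\eta$ from Proposition \ref{prop:straight}. Fix dense sequences $(u_k)$ in $C^0(\T^2,\C)$ and $(v_k)$ in $L^1_0(\A)$. Starting from $(\Psi_0,F_0)=(\id,R_\alpha)$, we construct deformed rotations $(\Psi_j,F_j)$ on $B_{\rho'}$ and integers $N_j,N'_j$ such that $g=F_j|_{\T^2}$ satisfies, for all $k,l\le j$,
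\begin{equation}\tag{$C_j$}
\Big\|S^g_{N_j}u_k-\int u_k\Big\|_0<\frac1j,\quad
\Big|\int(u_k\circ g^{N'_j})\,u_l-\int u_k\int u_l\Big|<\frac1j,\quad
\|S^g_{N_j}v_k\|_{L^1}<\frac1j .
\end{equation}
For fixed $N_j$ and $N_j'$, this condition is $C^0$-open among area-preserving maps. It thus holds on a closed ball of some radius $\epsilon_j>0$ around $F_j|_{\T^2}$.

Suppose that $(\Psi,F)=(\Psi_{j-1},F_{j-1})$ is constructed, with $\Psi=\id+D$. Choose $\rho''$ with $\Psi(B_{\rho'+1})\subset B_{\rho''}$. Let $(\Psi^i,F^i=R_\alpha+E^i)_i$ be given by Proposition \ref{prop:main} for $\rho''$ and $r=r_0+j$. For large $i$, Lemma \ref{lem:inv} gives a smooth real solution $\xi_i$ of
\[
\xi_i+D\circ(F+\xi_i)-D\circ F=E^i\circ\Psi ,
\]
and $\|\xi_i\|_r\to0$. This equation says that $\Psi\circ(F+\xi_i)=F^i\circ\Psi$, also at the level of lifts. Moreover $(\Psi^i\circ\Psi)^*\omega\to\Psi^*\omega$ in $C^r$. Hence $(\Psi^i\circ\Psi,F+\xi_i)$ is a deformed rotation on $B_{\rho'}$ for large $i$.

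The real parts of these pairs are equidistributing by Fact \ref{fact:conj}. So for every large $i$ they satisfy $(C_j)$ with suitable $N_j,N_j'$. We define $(\Psi_j,F_j)$ by taking $i$ so large that, in addition,
\[
\|\Psi_j^*\omega-\Psi_{j-1}^*\omega\|_{r_0+j}+\|F_j-F_{j-1}\|_{r_0+j}<2^{-j-1}\min(\eta,\epsilon_1,\dots,\epsilon_{j-1}).
\]

The limits $\Omega=\lim\Psi_j^*\omega$ and $F=\lim F_j$ exist in every $C^r$, and they satisfy the assumptions of Proposition \ref{prop:straight}. The map $g=F|_{\T^2}$ satisfies $(C_j)$ for every $j$. We draw three consequences.
\begin{itemize}
\item By the first inequality, the area is the only invariant probability measure. It has full support, so $g$ is minimal.
\item By the second one, $\int(u\circ g^{N'_j})\,\overline u\to0$ for every $u\in L^2$ with zero mean. So $g$ has no non-constant eigenfunction, that is, it is weakly mixing.
\item By the third one, a bounded function $w$ on $\A$ which is invariant under the lift of $g$ satisfies $\int vw=\int (S^g_{N_j}v)\,w\to0$ for every $v\in L^1_0(\A)$. So $w$ is constant, and the lift is ergodic.
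\end{itemize}
Finally, $g-R_\alpha$ has zero mean by Definition \ref{def:rot} b). All these properties pass to the conjugate $f$ given by Proposition \ref{prop:straight}.
\end{proof}

\section{Ergodicity for non-Brjuno numbers}\label{sec:erg}

The purpose of this section is to prove Proposition \ref{prop:main}. We fix a non-Brjuno number $\alpha$, together with $\rho$ and $r$.

\subsection{Choice of the resonances}

We first keep only well separated resonances.

\begin{lemma}\label{lem:arith}
There is a subsequence $(q_k)$ of $(Q_n)$ with the following properties. Put $\beta_k=q_k\alpha-p_k$, where $p_k$ is the integer nearest to $q_k\alpha$, and $\delta_k=q_k^{-1}\log(1/|\beta_k|)$. Then
\[
\mathrm{i)}\ \sum_k\delta_k=\infty,\qquad
\mathrm{ii)}\ \delta_k\ge q_k^{-1/10},\qquad
\mathrm{iii)}\ \log q_{k+1}\ge|\beta_k|^{-1/2}.
\]
\end{lemma}

\begin{proof}
The full sequence $(Q_n)$ satisfies i). Since $\sum Q_n^{-1/10}<\infty$, we keep i) when we discard the terms violating ii). Let $q<q'<q''$ be three consecutive remaining terms, with errors $\beta,\beta',\beta''$. Then
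\[
q'\ge\frac1{2|\beta|}\qquad\text{and}\qquad q''\ge\frac1{2|\beta'|}\ge\frac12\exp(q'^{\,9/10}).
\]
Hence $\log q''\ge|\beta|^{-1/2}$ when $q$ is large. We discard finitely many terms and keep every second one, choosing the parity which preserves i).
\end{proof}

By ii), we have $|\beta_k|\le\exp(-q_k^{9/10})$. So every fixed positive power of $|\beta_k|$ is eventually smaller than every fixed negative power of $q_k$. We use this without further comment.

\subsection{Lemmas on clocks}

Let $(\Psi,F)=(\id+D,R_\alpha+E)$ be a deformed rotation on $B_\rho$. In this subsection we write $q=q_k$ and $\beta=\beta_k$, and we consider a linear form
\[
\varphi=q\theta+my,\qquad m\in\Z,\quad 0<m<q.
\]
The function $\varphi\circ\Psi$ takes its values in $\C/\Z$. We put $s=|\Im(\varphi\circ\Psi)|$. On $B_\rho$ we have
\begin{equation}\label{eq:phase}
\varphi\circ\Psi\circ F=\varphi\circ\Psi+\beta \pmod 1,\qquad s\circ F=s .
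\end{equation}

\begin{defin}
Let $h\ge0$ and $U=\{x\in B_{\rho+1}: s(x)>qh\}$. A \emph{clock} on $U$ is a real function $\tau:U\to\C$ such that:
\begin{enumerate}[label=\alph*)]
\item $\tau\circ F=\tau+1$ on $U\cap B_\rho$;
\item $\tau$ is locally equal to $t\circ\Psi$ plus a constant, for a fixed linear form $t$ with real coefficients.
\end{enumerate}
Its \emph{size} is $\sup|\tau|+|t|$. We say that $(\Psi,F)$ is \emph{$(\varphi,h)$-ready} if $\|D\|_{r+1}\le q^{1/10}$ and $U$ carries a clock of size at most $q^{1/10}$. The set $U$ may be empty.
\end{defin}

For $A>0$ we consider the shear
\begin{equation}\label{eq:H}
H(z)=z+A\cos(2\pi\varphi(z))\,V,\qquad V=\frac{\varphi^\perp}{q}=\Big(-\frac mq,1\Big).
\end{equation}
The first lemma says that, with a clock, we can compose with $H$ as soon as $H$ is of moderate size outside $U$.

\begin{lemma}\label{lem:shear}
There is $a\in(0,1)$, depending only on $r$, such that the following holds for all large $k$. Assume that $(\Psi,F)$ is $(\varphi,h)$-ready, that its $C^r$ defect is at most $\eta_0/2$, and that
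\begin{equation}\label{eq:budget}
Ae^{2\pi qh}\le|\beta|^{-a}.
\end{equation}
Then there is a deformed rotation $(\Psi',F')=(\Psi+w,F+\xi)$ on $B_\rho$ such that:
\begin{enumerate}[label=\arabic*)]
\item $\Psi'=H\circ\Psi$ on $\T^2$;
\item $\|\Psi'^*\omega-\Psi^*\omega\|_r+\|\xi\|_r\le|\beta|^{1/2}$;
\item $|w-A\cos(2\pi\varphi\circ\Psi)V|\le|\beta|^{1/2}Ae^{2\pi s}$ on $B_{\rho+1}$;
\item $\|w\|_{r+1}\le A\exp(q^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=|\beta|^{-a}$, so that $L\ge q^2$ for large $k$. The letter $C$ denotes constants which depend only on $r$. We choose $a$ so small that the finitely many factors $L^C$ below are at most $|\beta|^{-1/3}$.

\emph{Definition of $w$.} On $U$ we set $\lambda=\varphi\circ\Psi-\beta\tau$. We consider
\[
w_0=A\cos(2\pi\varphi\circ\Psi)\,\frac{\varphi^\perp}{q}\quad\text{on }B_{\rho+1},
\qquad
w_1=A\cos(2\pi\lambda)\,\frac{(\varphi-\beta t)^\perp}{q}\quad\text{on }U.
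\]
Fix a smooth function $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We put
\[
\chi=\chi_0(s-qh),\qquad w=w_0+\chi\,(w_1-w_0).
\]
Then $w$ is smooth and real, and 1) holds because $s=0$ on $\T^2$. As $|\beta\tau|$ and $|\beta t|$ are at most $|\beta|q^{1/10}$, we have $|w_1-w_0|\le C|\beta|q^{1/10}Ae^{2\pi s}$. This gives 3). Since
\begin{equation}\label{eq:smax}
s\le2q(\rho+1+q^{1/10})\le q^{3/2},
\end{equation}
we also get $\|w\|_{r+1}\le Aq^C\exp(2\pi q^{3/2})$, hence 4).

Let $Z=\{s<qh+3\}$. The derivatives of $\varphi\circ\Psi$, of $\tau$ and of $\chi$ up to order $r+1$ are bounded by $q^C$. Therefore \eqref{eq:budget} gives
\begin{equation}\label{eq:onZ}
\|w_0\|_{r+1}\le L^C\quad\text{and}\quad\|w-w_0\|_{r+1}\le|\beta|L^C\qquad\text{on }Z.
\end{equation}

\emph{The form.} On $\{s>qh+2\}$ we have $w=w_1$, and $\lambda$ is locally an affine function of $\Psi$ with linear part $\varphi-\beta t$. So there $\Psi'=\Psi+w$ is locally the composition of $\Psi$ with a shear, and $\Psi'^*\omega=\Psi^*\omega$. On $Z$ we have $\Psi'=H\circ\Psi+(w-w_0)$, and $H$ preserves $\omega$. By \eqref{eq:onZ} we obtain, on the whole of $B_{\rho+1}$,
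\[
\|\Psi'^*\omega-\Psi^*\omega\|_r\le|\beta|L^C .
\]
In particular, the Jacobian of $\Psi'$ is at least $1/2$.

\emph{The dynamics.} By \eqref{eq:phase} and the clock equation, $\lambda\circ F=\lambda\pmod1$. Hence $w_1\circ F=w_1$. We also have $\chi\circ F=\chi$. Therefore
\[
\Delta:=w-w\circ F=(1-\chi)A\,\big[\cos(2\pi\varphi\circ\Psi)-\cos(2\pi(\varphi\circ\Psi+\beta))\big]V .
\]
This function vanishes where $s\ge qh+2$, and $\|\Delta\|_r\le|\beta|L^C$.

With $D'=D+w$, condition b) of Definition \ref{def:rot} for $(\Psi',F+\xi)$ reads
\[
\xi+D'\circ(F+\xi)-D'\circ F=\Delta .
\]
If $x\in B_\rho$ and $s(x)<qh+5/2$, then the ball of radius $L^{-2}$ around $F(x)$ lies in $Z$, because $s$ is $q^2$-Lipschitz. On $Z$ we have $\|D'\|_{r+1}\le L^C$. So Lemma \ref{lem:inv} solves the equation on $B_\rho\cap\{s<qh+5/2\}$, with $\|\xi\|_r\le|\beta|L^C$. By uniqueness, $\xi$ is real and vanishes where $\Delta$ does. We extend it by $0$ to $B_\rho$. This proves 2), and conditions a) and c) of Definition \ref{def:rot} follow from 2) and 1).
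\end{proof}

The second lemma is the heart of the proof. A shear which reaches a large size at height $h'$ creates a clock beyond that height, for a linear form with a slightly different direction.

\begin{lemma}\label{lem:clock}
In the setting of Lemma \ref{lem:shear}, assume that
\[
A=q^3e^{-2\pi qh'}\qquad\text{with }h'\ge q^{-1/5}.
\]
Let $q'=q_{k+1}$ and $\varphi'=q'\theta+m'y$, where $m'<q'$ is an integer such that
\[
\nu:=\frac{m'}{q'}-\frac mq\in[q^{-2},2q^{-2}].
\]
If $k$ is large, then $(\Psi',F')$ is $(\varphi',h')$-ready.
\end{lemma}

\begin{proof}
Note that $A\le q^{-2}$. Let $U'=\{|\Im(\varphi'\circ\Psi')|>q'h'\}$. For $x\in B_{\rho+1}$, write $\varphi(\Psi(x))=u+iv$, so that $s=|v|$. We have $\varphi'/q'=\varphi/q+\nu y$, and hence $\varphi'(V)/q'=\nu$. By 3) of Lemma \ref{lem:shear},
\begin{equation}\label{eq:height}
\frac{\Im\varphi'(\Psi'(x))}{q'}=\frac vq-\nu A\sin(2\pi u)\sinh(2\pi v)+\mathcal R,
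\qquad
|\mathcal R|\le q^{-3/2}+2|\beta|^{1/2}Ae^{2\pi s}.
\end{equation}
The term $q^{-3/2}$ bounds the contribution of the $y$-coordinate of $\Psi(x)$, which is at most $\nu(\rho+1+q^{1/10})$.

\emph{On $U'$ the phase $u$ avoids an interval.} Let $x\in U'$. If $s\le1$, the right-hand side of \eqref{eq:height} is at most $2/q<h'$ in modulus, which is impossible. So $s>1$. Let $\varsigma(x)=\pm1$ be the sign of $\Im\varphi'(\Psi'(x))$, and put $\iota(x)=\varsigma(x)\,\mathrm{sign}(v)$. The function $\iota$ is locally constant on $U'$ and is $\sigma$-invariant. We claim that
\begin{equation}\label{eq:gap}
\mathrm{dist}\big(u-\iota(x)/4,\ \Z\big)\ge1/12 .
\end{equation}
If not, then $\iota\sin(2\pi u)\ge\sqrt3/2$, and so $\varsigma\sin(2\pi u)\sinh(2\pi v)\ge e^{2\pi s}/3$. We multiply \eqref{eq:height} by $\varsigma$ and use $\nu/3-2|\beta|^{1/2}\ge q^{-2}/4$. With $b=s-qh'$, this gives
\[
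0<\frac bq+q^{-3/2}-\frac q4\,e^{2\pi b}.
\]
This is false for $b\le-1$, since then $b/q+q^{-3/2}<0$. It is also false for $b\ge-1$ and $q$ large, since then $e^{2\pi b}\ge e^{-2\pi}(b+2)$. This proves \eqref{eq:gap}.

\emph{The new clock.} By \eqref{eq:gap}, the function $\varphi\circ\Psi$ has a continuous lift $\hat\varphi:U'\to\C$ whose real part lies in $[\iota/4+1/12,\ \iota/4+11/12]$. We define
\[
\tau'=\frac{\hat\varphi+\varphi(w)}{\beta},
\]
where $\varphi(w)$ is the linear form $\varphi$ applied to the vector $w\in\C^2$. This function is real. Since $\beta\tau'=\varphi\circ\Psi'\pmod1$, it is locally equal to $(\varphi/\beta)\circ\Psi'$ plus a constant.

Let $x\in U'\cap B_\rho$. As $\Im(\varphi'\circ\Psi')$ is $F'$-invariant, $F'(x)$ lies in $U'$ and has the same sign $\varsigma$. Put
\[
\zeta=\xi(x)+D(F'(x))-D(F(x)),
\]
so that $\Psi(F'(x))=\Psi(F(x))+\zeta$. By \eqref{eq:phase},
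\[
\varphi(\Psi(F'(x)))=\varphi(\Psi(x))+\beta+\varphi(\zeta)\pmod1,
\qquad
|\beta+\varphi(\zeta)|\le q^2|\beta|^{1/2}<\tfrac1{12}.
\]
Since $s(x)>1$, we get $\iota(F'(x))=\iota(x)$. The real parts of $\hat\varphi(x)$ and $\hat\varphi(F'(x))$ then lie in the same interval of length $5/6$. Hence the equality
\[
\hat\varphi(F'(x))-\hat\varphi(x)=\beta+\varphi(\zeta)
\]
holds in $\C$. On the other hand, subtracting the identities b) of Definition \ref{def:rot} for the two pairs gives $w(F'(x))-w(x)=-\zeta$. Therefore $\tau'(F'(x))=\tau'(x)+1$.

\emph{Sizes.} By \eqref{eq:smax} and 4) of Lemma \ref{lem:shear}, both $\|D+w\|_{r+1}$ and the size of $\tau'$ are at most $\exp(2q^2)/|\beta|$. By Lemma \ref{lem:arith}, for large $k$,
\[
2q^2+\log(1/|\beta|)\le\tfrac1{10}|\beta|^{-1/2}\le\tfrac1{10}\log q' .
\]
So both are at most $q'^{\,1/10}$.
\end{proof}

\subsection{Lemma for large shears}

\begin{lemma}\label{lem:equi}
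Consider a sequence of shears $H$ of the form \eqref{eq:H}, with $q\in\{q_k\}$ tending to infinity, $m\ge1$, $\kappa=m/q\to0$ and $A=q^3$. Then the maps $g=H^{-1}\circ R_\alpha\circ H$ form an equidistributing sequence.
\end{lemma}

\begin{proof}
We have $H^{-1}(\theta,c)=(\theta,c)-A\cos(2\pi(q\theta+mc))V$. We will use that
\[
I(x)=\int_\T e^{ix\cos2\pi\theta}\,d\theta\longrightarrow0\qquad\text{as }|x|\to\infty .
\]
By density, it suffices to check (E1) and (E2) on characters, and (E3) on functions $e^{2\pi ij\theta}v(y)$ with zero integral.

Let $u=e^{2\pi ij\theta}v(y)$ with $0<|j|<q$. Then $u\circ H^{-1}(\theta,c)$ is the product of $e^{2\pi ij\theta}$ by a $1/q$-periodic function of $\theta$. So its circle averages vanish.

For $u=e^{2\pi ily}$ with $l\ne0$, the circle averages have modulus $|I(2\pi lA)|$, which tends to $0$. This proves (E1).

For $u=v(y)$ with $\int_\R v=0$, the circle average at level $c$ is $(v*\mu_A)(c)$, where $\mu_A$ is the density of the law of $A\cos2\pi\theta$. Since $\mu_A$ is a dilation of $\mu_1\in L^1(\R)$,
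\[
\|v*\mu_A\|_{L^1}\le\int_\R|v(t)|\,\|\mu_1(\cdot-t/A)-\mu_1\|_{L^1}\,dt\longrightarrow0 .
\]
This proves (E3).

For (E2), choose $N\ge1$ such that $N|\beta|$ is within $|\beta|$ of $1/2$. Then $|\sin\pi N\beta|\ge1/2$, and
\[
g^N(z)=z+(N\alpha,0)+2A\sin(\pi N\beta)\,\sin(2\pi\varphi(z)+\pi N\beta)\,V .
\]
Let $u=e^{2\pi i(j\theta+ly)}$ be a non-constant character. The Fourier modes of $u\circ g^N$ lie in $(j,l)+\Z(q,m)$. So $u\circ g^N$ is eventually orthogonal to any fixed character other than $u$. Its scalar product with $u$ has modulus
\[
\big|I\big(4\pi A(l-j\kappa)\sin\pi N\beta\big)\big| .
\]
Since $m\ge1$ and $\kappa\to0$, the integer $lq-jm$ is eventually non-zero. Then $|l-j\kappa|\ge1/q$, and the argument of $I$ tends to infinity.
\end{proof}

\subsection{Proof of the realization}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix a large index $k_0$, and put $d_k=a\delta_k/(8\pi)$. By Lemma \ref{lem:arith} ii), we have $d_k\ge q_k^{-1/5}$ for $k\ge k_0$. We define heights by $h_{k_0}=2(\rho+1)$ and
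\[
h_{k+1}=
\begin{cases}
h_k-d_k&\text{if }h_k>2d_k,\\
0&\text{otherwise.}
\end{cases}
\]
We stop at the first index $n\ge k_0$ for which $h_{n+1}=0$. \emph{This index exists because $\sum\delta_k=\infty$.} For $k_0\le k\le n$, put
\[
A_k=q_k^3\,e^{-2\pi q_kh_{k+1}} .
\]
Since $h_k-h_{k+1}\le2d_k$, we have
\[
A_ke^{2\pi q_kh_k}\le q_k^3\,|\beta_k|^{-a/2}\le|\beta_k|^{-a},
\]
which is \eqref{eq:budget}. For $k<n$ we have $h_{k+1}>d_k\ge q_k^{-1/5}$, and so $A_k\le q_k^{-2}$. The last amplitude is $A_n=q_n^3$.

Let $m_{k_0}=1$. As $q_{k+1}\ge q_k^2$, we can choose integers $m_k$ such that $m_{k+1}/q_{k+1}-m_k/q_k$ lies in $[q_k^{-2},2q_k^{-2}]$. All the ratios $m_k/q_k$ are then positive and at most $q_{k_0}^{-1}+2\sum_{k\ge k_0}q_k^{-2}$. Put $\varphi_k=q_k\theta+m_ky$, and let $H_k$ be the corresponding shear of amplitude $A_k$.

The pair $(\id,R_\alpha)$ is $(\varphi_{k_0},h_{k_0})$-ready, because the set $U$ is empty. For $k=k_0,\dots,n-1$, we apply Lemma \ref{lem:shear} and then Lemma \ref{lem:clock}. This turns a $(\varphi_k,h_k)$-ready pair into a $(\varphi_{k+1},h_{k+1})$-ready pair. We finish by applying Lemma \ref{lem:shear} at the index $n$. Throughout, the $C^r$ defect is at most $\sum_{k\ge k_0}|\beta_k|^{1/2}$. This is less than $\eta_0/2$, and it tends to $0$ as $k_0\to\infty$.

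The real part of the final pair is
\[
K^{-1}\circ(H_n^{-1}\circ R_\alpha\circ H_n)\circ K,\qquad K=H_{n-1}\circ\dots\circ H_{k_0}.
\]
The map $K$ moves the points of $\T^2$ by at most $2\sum_{k\ge k_0}q_k^{-2}$. Letting $k_0\to\infty$, we get an equidistributing sequence by Lemma \ref{lem:equi} and Fact \ref{fact:conj}.
\end{proof}

\section{Straightening the complex structure}\label{sec:straight}

We use the Newlander--Nirenberg theorem \cite{NN} and the following form of H\"ormander's estimate (\cite{Ho}, \cite[Ch.~VIII, \S6]{Dem}). Let $W$ be a Stein surface and let $\psi$ be a smooth strictly plurisubharmonic function on $W$. Endow $W$ with the K\"ahler metric $i\partial\bar\partial\psi$. Then every $\bar\partial$-closed $(2,1)$-form $G$ with $\int|G|^2e^{-\psi}<\infty$ is equal to $\bar\partial Y$, for a $(2,0)$-form $Y$ with $\int|Y|^2e^{-\psi}\le\int|G|^2e^{-\psi}$.

\begin{proof}[Proof of Proposition \ref{prop:straight}]
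Take $\rho'=2\rho+20$. We call a quantity \emph{small} if it tends to $0$ as $\Omega\to\omega$ and $E\to0$ in the $C^\infty$ topology. Every neighbourhood for this topology contains a $C^{r_0}$ ball for some $r_0$, so it suffices to construct $f$ with $|f-R_\alpha|_\rho$ small.

\emph{The complex structure.} We have $\Omega\wedge\Omega=0$ and $\Omega\wedge\overline\Omega\ne0$. So the kernel of $\Omega$ in the complexified tangent bundle is the $(0,1)$ bundle of an almost complex structure $J$, which is close to the standard one. This kernel is involutive because $d\Omega=0$. By the Newlander--Nirenberg theorem, $J$ is a complex structure. For it, $\Omega$ is a holomorphic $2$-form without zeros, and $\sigma$ is antiholomorphic.

\emph{Holomorphic coordinates.} The function $\psi=(\Im\theta)^2+(\Im y)^2$ is strictly plurisubharmonic for $J$, and $i\partial\bar\partial\psi$ is close to a flat metric. The domain $W=\{\psi<\rho'^2\}$ contains the closure of $B_{\rho+5}$. It is Stein for $J$, since $-\log(\rho'^2-\psi)$ is a strictly plurisubharmonic exhaustion.

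Let $\gamma_1$ and $\gamma_2$ be the $(0,1)$ parts of $d\theta$ and $dy$ with respect to $J$. They are small and $\bar\partial$-closed. H\"ormander's estimate, applied to $\gamma_j\wedge\Omega$, gives functions $u_j$ with $\bar\partial u_j=\gamma_j$ which are small in $L^2(W)$. By interior elliptic estimates, they are of class $C^\infty$ and are $C^1$-small on $B_{\rho+5}$. Replacing $u_j$ by $\frac12(u_j+\overline{u_j\circ\sigma})$, we may assume that they are real.

The map $\Phi=\id-(u_1,u_2)$ is then a real embedding of $B_{\rho+5}$, holomorphic from $J$ to the standard structure. Its image contains $B_{\rho+4}$. There we have $\Phi_*\Omega=b\,\omega$, where $b$ is real, holomorphic and close to $1$. As $\Phi$ preserves $\T^2$ and $\Omega|_{\T^2}=\omega|_{\T^2}$, we have $\int_{\T^2}b=1$.

\emph{Symplectic coordinates.} Put $c(y)=\int_\T b(\theta,y)\,d\theta$ and
\[
\Theta(\theta,y)=\Big(\frac1{c(y)}\int_0^\theta b(t,y)\,dt,\ \int_0^yc(t)\,dt\Big).
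\]
This defines a real holomorphic map from $B_{\rho+3}$ to $\X$, which is $C^1$-close to the identity and satisfies $\Theta^*\omega=b\,\omega$. So $\Xi=\Theta\circ\Phi$ is a real embedding of $B_{\rho+2}$, close to the identity, with $\Xi^*\omega=\Omega$. In particular, $\Xi$ restricts to an area-preserving diffeomorphism of $\T^2$.

The map $f=\Xi\circ F\circ\Xi^{-1}$ is defined and real on $B_\rho$, and $|f-R_\alpha|_\rho$ is small. It preserves $\omega$, hence the kernel of $\omega$, so it is holomorphic.
\end{proof}

\section{Rigidity for Brjuno numbers}\label{sec:brjuno}

We now prove Theorem \ref{thm:C}, so $\alpha$ is a Brjuno number. The notation of Section \ref{sec:erg} is no longer in use. Put $D(\rho,s)=\{|\Im\theta|\le\rho,\ |\Im y|\le s\}$. Let $\mathcal C$ be the set of analytic diffeomorphisms $g=R_\alpha+P$ of $\T^2$ such that:
\begin{enumerate}[label=\roman*)]
\item $g$ has no periodic point;
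\item $\int P\,d\mu=0$ for some invariant probability measure $\mu$;
\item for every $n\ge1$, every essential simple closed $C^1$ curve of $\A$ meets its image under the lift of $g^n$.
\end{enumerate}
The set $\mathcal C$ is invariant under conjugacy by analytic diffeomorphisms of the form $\id+u$. It contains every $f\in\Symp$ without periodic points. Indeed, the algebraic area between a curve and its image under $f^n$ is $n$ times the mean vertical displacement, which is zero.

\begin{lemma}\label{lem:kam}
Fix $\rho_0\in(0,1]$, and let $\epsilon>0$ be small enough. Put $M=\epsilon^{-1/100}$, let $N$ be the largest $Q_n$ not exceeding $M$, and put $d=\log(1/\epsilon)/N$. Assume that $\rho_0/2+d\le\rho\le1$ and $1/M\le s\le1$.

Let $g=R_\alpha+P\in\mathcal C$, with $P$ holomorphic and $|P|\le\epsilon$ on $D(\rho,s)$. Then there is an analytic $u$ with $\|u\|_{C^2(\T^2)}\le\epsilon^{1/2}$ such that
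\[
g_+=(\id+u)^{-1}\circ g\circ(\id+u)=R_\alpha+P_+
\]
satisfies $|P_+|\le\epsilon^{21/20}$ on $D(\rho-d,s/20)$.
\end{lemma}

\begin{proof}
\emph{Averaging.} Write $P=\sum_jP_j(y)e^{2\pi ij\theta}$ and $P_0=(a,b)$, so that $|a|,|b|\le\epsilon$ for $|\Im y|\le s$. Let
\[
u=\sum_{0<|j|<N}\frac{P_j(y)}{e^{2\pi ij\alpha}-1}\,e^{2\pi ij\theta}.
\]
Then $|u|\le M^2\epsilon$ on $D(\rho,s)$. Since $d,s\ge1/M$, each derivative costs a factor $O(M)$ in Cauchy's inequalities. This gives the $C^2$ bound on $u$, and shows that $g_+$ is defined on $D(\rho-d,s/2)$. There we have
\[
P_+=P_0+\sum_{|j|\ge N}P_je^{2\pi ij\theta}+\big(P\circ(\id+u)-P\big)-\big(u\circ g_+-u\circ R_\alpha\big).
\]
The sum is $O(M\epsilon e^{-2\pi Nd})=O(\epsilon^2)$. The last two terms are $O(M^3\epsilon^2)$ and $O(M^3\epsilon\sup|P_+|)$. Hence $|P_+|\le2\epsilon$, and then
\[
|P_+-P_0|\le\epsilon^{1.9}\qquad\text{on }D(\rho-d,s/2).
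\]

\emph{No vertical drift.} Property iii), applied to horizontal circles, gives $|b|\le\epsilon^{1.9}$ on $\R$. By the three lines theorem, $|b|\le\epsilon^{1.85}$ for $|\Im y|\le s/20$. So on $D(\rho-d,s/20)$,
\begin{equation}\label{eq:nf}
g_+(\theta,y)=(\theta+\alpha+a(y),y)+E(\theta,y),\qquad|E|\le\epsilon^{1.8}.
\end{equation}

\emph{No twist.} We claim that $|a'|<\epsilon^{1.1}$ on $\R$. We follow Birkhoff's argument for finding periodic points of twist maps. Suppose that $\gamma=|a'(y_*)|\ge\epsilon^{1.1}$ for some real $y_*$, and put $\ell=\epsilon^{0.2}$. Below, $o(\cdot)$ refers to $\epsilon\to0$.

Since $|a''|=O(\epsilon^{0.98})$ for $|\Im y|\le s/2$, we have $a'=a'(y_*)+o(\gamma)$ on the disk $|y-y_*|\le3\ell$. Let $n=\lceil1/(\gamma\ell)\rceil$, so that $1\le n\gamma\ell\le2$ and $n\le2\epsilon^{-1.3}$. The image of $[y_*-\ell,y_*+\ell]$ under $\alpha+a$ has length at least $1/n$. So this interval contains a point $\hat y$ with $\alpha+a(\hat y)=p/n$ for some $p\in\Z$.

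Let $c=\rho_0/8$. Take $\theta$ real and $y$ complex with $|y-\hat y|\le c\ell$, and let $(\theta_j,y_j)$ be the lifted orbit of $(\theta,y)$. By \eqref{eq:nf} and induction on $j\le n$,
\[
|y_j-y|\le2\epsilon^{1/2}=o(\ell),\qquad
\theta_j=\theta+\frac{jp}n+j\,a'(y_*)(y-\hat y)+o(1).
\]
In particular $|\Im\theta_j|\le2c+o(1)<\rho_0/2$, so the orbit stays in the domain of \eqref{eq:nf}.

On the circle $|y-\hat y|=c\ell$ we have $|n\,a'(y_*)(y-\hat y)|\ge c$. By Rouch\'e's theorem, the equation $\theta_n=\theta+p$ has exactly one solution $y=Y(\theta)$ inside this circle, and this solution is simple. So $Y$ is real, analytic and $1$-periodic. By iii), the lift of $g_+^n$ sends some point of the graph of $Y$ into this graph. The image has the same first coordinate modulo $1$, so the point is periodic. This contradicts i), and the claim is proved.

\emph{Conclusion.} The oscillation of $a$ on $\T$ is at most $\epsilon^{1.1}$. By ii) and \eqref{eq:nf}, its integral for some probability measure is at most $\epsilon^{1.8}$ in modulus. So $|a|\le2\epsilon^{1.1}$ on $\R$. By the three lines theorem, $|a|\le\epsilon^{1.09}$ for $|\Im y|\le s/20$. Together with \eqref{eq:nf}, this proves the lemma.
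\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\rho_0=\min(\rho/2,1)$, $\epsilon_k=\epsilon^{(21/20)^k}$ and $s_k=20^{-k}\rho_0$. Let $M_k,N_k,d_k$ be associated with $\epsilon_k$ as in Lemma \ref{lem:kam}. If $\epsilon$ is small, then $s_k\ge1/M_k$ for every $k$.

We have $d_k=100\log M_k/N_k$. For the indices $k$ with $N_k=Q_n$, the numbers $\log M_k$ form a geometric progression of ratio $21/20$ which is bounded by $\log Q_{n+1}$. Hence
\[
\sum_kd_k\le2100\sum_{Q_n\ge N_0}\frac{\log Q_{n+1}}{Q_n}.
\]
As $\alpha$ is a Brjuno number, this is at most $\rho_0/2$ when $\epsilon$ is small. So we can iterate Lemma \ref{lem:kam} indefinitely, starting from $f$ on $D(\rho_0,\rho_0)$. Since $\sum_k\epsilon_k^{1/2}$ is small, the compositions $(\id+u_0)\circ\dots\circ(\id+u_k)$ are bounded in $C^2$ and converge in $C^1$ to a diffeomorphism of $\T^2$. This diffeomorphism conjugates $f$ to $R_\alpha$.
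\end{proof}

\appendix

\section{A result on local inversion}

\begin{lemma}\label{lem:inv}
For every $r\ge1$ there is $C>0$ with the following property. Let $\Lambda\ge2$, let $U\subset\X$ be open, and let $F=R_\alpha+E$ be smooth on $U$ with $\|E\|_r\le\Lambda$. Let $\Psi=\id+D$ be smooth on the $1/\Lambda$-neighbourhood of $F(U)$, with $\|D\|_{r+1}\le\Lambda$ and with Jacobian at least $1/2$. If $\Delta:U\to\C^2$ is smooth and $\|\Delta\|_r\le\Lambda^{-2C}$, then the equation
\[
\xi+D\circ(F+\xi)-D\circ F=\Delta
\]
has a unique solution with $|\xi|\le\Lambda^{-C}$. This solution is smooth, and $\|\xi\|_r\le\Lambda^C\|\Delta\|_r$.
\end{lemma}

\begin{proof}
By Cramer's rule, $(d\Psi)^{-1}$ is bounded by a fixed power of $\Lambda$. We apply the inverse function theorem at each point $F(x)$. It gives constants $C_1,C_2,C_3$, depending only on $r$, such that $\Psi$ is injective on the ball of radius $\Lambda^{-C_1}$ around $F(x)$, the image of this ball contains the ball of radius $\Lambda^{-C_2}$ around $\Psi(F(x))$, and the inverse branch $G$ has derivatives of order $1,\dots,r+1$ bounded by $\Lambda^{C_3}$. The higher derivatives of $G$ are also bounded uniformly in $x$. Near $x$, the solution is
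\[
\xi=G(\Psi\circ F+\Delta)-G(\Psi\circ F)=\int_0^1dG(\Psi\circ F+t\Delta)\cdot\Delta\,dt .
\]
The estimate follows from the chain rule.
\end{proof}

\end{document}
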